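\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\id}{\textup{id}}
\newcommand{\diag}{\textup{diag}}
\newcommand{\dist}{\textup{dist}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\au}{\sim_{a.u.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{$W$-stability and a local--global principle for separable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
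We determine which separable $C^*$-algebras absorb the Razak--Jacelon algebra $W$: one has $A\cong A\otimes W$ if and only if $A$ is $\cZ$-stable, $A$ has no nonzero unital quotient, and $A\otimes\cO_\infty$ is $\cO_2$-stable. This comes from a local--global principle: a $^*$-homomorphism between separable $C^*$-algebras becomes invertible (stably, and up to approximate unitary equivalence) on tensoring with $\cZ$ if and only if it does so on tensoring with $W$ and on tensoring with $\cO_\infty$. We also extend strong self-absorption, together with its permanence properties, to nonunital algebras. In particular, we show that $W$-stability passes to extensions and we find exactly when it passes to hereditary subalgebras, answering a question of Schafhauser, Tikuisis and White. Simplicity, nuclearity, exactness and the UCT are not assumed.
\end{abstract}

\maketitle

\section{Introduction} \label{introduction}

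Much of the classification theory of $C^*$-algebras rests on tensorial absorption. Kirchberg's absorption theorems for the Cuntz algebras $\cO_2$ and $\cO_\infty$ underlie the Kirchberg--Phillips theorem (see \cite{Rordam}), and absorption of the Jiang--Su algebra $\cZ$ is the regularity hypothesis under which the Elliott Programme has been completed for unital simple nuclear algebras satisfying the UCT (see \cite{CGSTW}). Toms and Winter \cite{TW} isolated what these three algebras have in common. They call a separable unital $C^*$-algebra $E\neq\mathbb{C}$ \emph{strongly self-absorbing} if $\id_E\otimes 1_E:E\to E\otimes E$ is approximately unitarily equivalent to an isomorphism. A $C^*$-algebra $A$ is `$E$-stable' if $A\cong A\otimes E$, and the strength of the theory is that it applies to every separable $A$.

\begin{theorem}[Toms--Winter \cite{TW}, Winter \cite{WinterZ}] \label{tw}
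Let $E$ be unital and strongly self-absorbing. Then $E$ is simple, nuclear and $\cZ$-stable, and either is purely infinite or has a unique tracial state. A separable $C^*$-algebra $A$ is $E$-stable if and only if $\id_A\otimes1_E$ is approximately unitarily equivalent (via multiplier unitaries) to an isomorphism. Among separable $C^*$-algebras, $E$-stability passes to hereditary subalgebras, quotients, extensions and inductive limits.
\end{theorem}

The stably finite counterpart of $\cO_\infty$ is $\cZ$, but a stably finite counterpart of $\cO_2$ cannot have a unit. Building on work of Razak \cite{Razak}, Jacelon \cite{Jacelon} proposed a candidate: a simple, nuclear, stably projectionless algebra $W$ with $K_*(W)=0$ which is \emph{monotracial}, i.e.\ has a unique tracial state and no unbounded traces. He conjectured that $W\otimes W\cong W$, and this is now known.

\begin{theorem}[Elliott--Gong--Lin--Niu \cite{EGLN}, Castillejos--Evington \cite{CE}; see also Nawata \cite{Nawata}] \label{mono}
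If $A$ is simple, separable, nuclear and monotracial, then $A\otimes W\cong W$.
\end{theorem}

The conjecture was part of a wider programme in \cite{Jacelon}. The aims were to find a well-behaved notion of strong self-absorption that includes $W$, to relate $W$-stability to asymptotically central sequences, and to give $W$ a role in classification comparable to those of $\cO_\infty$ and $\cZ$. For nuclear algebras a good deal is known. A simple, separable, nuclear, $\cZ$-stable, $KK$-contractible algebra with a nonzero trace is $W$-stable \cite{EGLN,CE}. Nawata \cite{Nawata} has characterized $W$ by its central sequences. A recent preprint \cite{OpenAI} confirms Robert's conjecture that, for separable nuclear $A$, the algebra $A\otimes W\otimes\cK$ is determined by the cone of extended traces of $A$. These results do not say how to recognize a $W$-stable algebra in general. It has not even been known whether $W$-stability passes to extensions, or which hereditary subalgebras inherit it; this is Problem XVII(1) of \cite{STW}. Our first theorem supplies the missing criterion.

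\begin{theorem} \label{absorption}
The following are equivalent for a separable $C^*$-algebra $A$.
\begin{enumerate}[(i)]
\item $A\cong A\otimes W$.
\item $A$ is $\cZ$-stable, $A$ has no nonzero unital quotient, and $A\otimes\cO_\infty$ is $\cO_2$-stable.
\item $A$ is $\cZ$-stable, and for every finite set $F\subset A$ and $\epsilon>0$ there are $n\in\mathbb{N}$ and a unitary multiplier $u$ of $M_{n+1}(A)$ such that
\begin{equation} \label{razak}
\|u\,\diag(\overbrace{a,\ldots,a}^{n},0)\,u^*-\diag(\overbrace{a,\ldots,a}^{n+1})\|<\epsilon\qquad\text{for every } a\in F.
\end{equation}
\end{enumerate}
\end{theorem}

In particular, for every separable $A$,
\[
A\otimes\cZ\otimes\cK\cong A\otimes W\otimes\cK\quad\Longleftrightarrow\quad A\otimes\cO_\infty\cong A\otimes\cO_2,
\]
so $W$ is to $\cZ$ exactly what $\cO_2$ is to $\cO_\infty$. Condition (iii) is a criterion of McDuff type. The two matrices in (\ref{razak}) are the two boundary conditions of Razak's building blocks.

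In section \ref{nonunital} we extend the definition of `strongly self-absorbing' to nonunital algebras by reversing an arrow. In place of a unit $\mathbb{C}\to D$, we ask for a map from $D$ \emph{into} a unital strongly self-absorbing algebra. The definition agrees with that of \cite{TW} for unital $D$, it includes $W$, and it has the expected permanence properties. For $W$ these read as follows.

\begin{theorem} \label{permanence}
Among separable $C^*$-algebras, $W$-stability passes to ideals, quotients, extensions and inductive limits. A hereditary subalgebra of a separable $W$-stable $C^*$-algebra is $W$-stable if and only if it has no nonzero unital quotient.
\end{theorem}

The last condition cannot be dropped, since $\cO_2$ is a corner of $\cO_2\otimes\cK\cong\cO_2\otimes W$.

Theorem \ref{absorption} follows from our main result, which describes the role of $W$ in classification. Call a $^*$-homomorphism $\varphi$ an \emph{equivalence} if $\varphi\otimes\id_\cK$ is approximately unitarily equivalent to an isomorphism, and write $\cQ$ for the universal UHF algebra.

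\begin{theorem} \label{localglobal}
Let $\varphi:A\to B$ be a $^*$-homomorphism between separable $C^*$-algebras. The following are equivalent.
\begin{enumerate}[(i)]
\item $\varphi\otimes\id_\cZ$ is an equivalence.
\item $\varphi\otimes\id_W$ and $\varphi\otimes\id_{\cO_\infty}$ are equivalences.
\item $\varphi\otimes\id_D$ is an equivalence for $D=W$, for $D=\cQ\otimes\cO_\infty$, and for $D=\cO_{p+1}$ for every prime $p$.
\end{enumerate}
If these hold and $\varphi$ is nondegenerate, then $\varphi\otimes\id_\cZ$ is itself approximately unitarily equivalent to an isomorphism.
\end{theorem}

The purely infinite algebras in (iii) have $K_0$-groups $\mathbb{Q}$ and $\mathbb{Z}/p$, and one may think of $W$ as the remaining, archimedean, place. The theorem has to be about maps. Indeed, if $\cZ_0$ is the stably projectionless algebra of \cite{GL}, then $\cZ\otimes\cK$ and $\cZ_0\otimes\cK$ are not isomorphic, although they become so on tensoring with either $W$ or $\cO_\infty$.

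The closest earlier result is Schafhauser's $KK$-rigidity theorem \cite{Schafhauser}. It says that unital, simple, separable, nuclear, $\cZ$-stable algebras are isomorphic if some embedding between them is invertible on $KK$-theory and traces. In Theorem \ref{localglobal}, tensoring with $\cO_\infty$ stands in for $KK$-theory and tensoring with $W$ stands in for traces, and every hypothesis on the algebras except separability disappears. Classification outside the nuclear class has only recently begun, with results on particular reduced free products; see \cite{ELN}, and \cite{NawataFree} for their tensor products with $W$.

The proof has two ingredients. The first is a five lemma: for fixed $\varphi$, the class of algebras $X$ for which $\varphi\otimes\id_{X\otimes\cZ}$ is an equivalence is closed under extensions. When $\varphi$ is the unit map of a strongly self-absorbing algebra, this is the extension theorem of \cite{TW} and \cite{Kirchberg}, and we borrow from there the idea of running a path of unitaries along a quasicentral approximate unit. The second is that $\cZ$ is an inductive limit of copies of an extension of $\cO_\infty$ by $W$. This is modelled on R\o rdam and Winter's description of $\cZ$ in terms of two UHF algebras \cite{RW}, and on its use by Winter \cite{WinterLoc}. We rely on known classification theorems, but only for fixed nuclear model algebras, never for $A$ or $B$.

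Section \ref{equivalences} fixes notation and shows that equivalences are implemented by paths of unitaries. The five lemma is proved in section \ref{five}. In section \ref{construction} we build $\cZ$ from $W$ and $\cO_\infty$ and prove Theorem \ref{localglobal}. Section \ref{nonunital} treats nonunital strongly self-absorbing algebras and contains Theorem \ref{permanence}, and section \ref{stability} contains Theorem \ref{absorption} and some of its consequences.

\section{Equivalences} \label{equivalences}

All $C^*$-algebras are separable, except those formed from multiplier algebras or sequence algebras. We write $\otimes$ for the maximal tensor product, which is exact and commutes with inductive limits. (In the theorems above, the choice of tensor product is immaterial.) We write $B_\infty=\ell_\infty(B)/c_0(B)$ and regard $B$ as the subalgebra of constant sequences. A map $\varphi:A\to B$ is \emph{nondegenerate} if $\varphi(A)B$ is dense in $B$.

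\subsection*{Unitaries.} Let $U(B)$ be the group of unitaries of the form $1+b$, $b\in B$, in the forced unitization of $B$. We write $\varphi\au\psi$ for approximate unitary equivalence implemented by elements of $U(B)$. This relation is compatible with composition on both sides. Elements of $U(B_\infty)$ lift to sequences in $U(B)$, and paths of unitaries starting at $1$ lift along surjections.

If $B$ is stable, then every unitary in $M(B)$ is a product of exponentials \cite{CH}, and hence is a strict limit of elements of $U(B)$. For maps into stable algebras we may therefore use multiplier unitaries to verify $\au$.

\subsection*{Approximate isomorphisms.} We call $\varphi:A\to B$ an \emph{approximate isomorphism} if $\varphi\au\gamma$ for some isomorphism $\gamma$. Thus $\varphi$ is an equivalence if $\varphi\otimes\id_\cK$ is an approximate isomorphism. We use the following standard facts.
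\begin{enumerate}[(E1)]
\item If $\varphi$ is an approximate isomorphism or an equivalence, then $\varphi\otimes\id_X$ is an equivalence for every $X$. This follows from the previous paragraph.
\item By Elliott's intertwining argument \cite[Corollary 2.3.4]{Rordam}, $\varphi$ is an approximate isomorphism if and only if it is invertible modulo $\au$. So if two of $\varphi$, $\psi$ and $\psi\circ\varphi$ are approximate isomorphisms (or equivalences), then so is the third.
\item If $\varphi\au\gamma$ with $\gamma$ an isomorphism, then $\varphi$ is injective, and for each ideal $I$ of $A$ the ideal generated by $\varphi(I)$ is $\gamma(I)$. In particular, equivalences are injective and have full range.
\item The inclusion of a full hereditary subalgebra $B_0\subset B$ is an equivalence. Indeed, by \cite{Brown} there is an isomorphism $B\otimes\cK\to B_0\otimes\cK$ of the form $x\mapsto vxv^*$, where $v$ is an isometry in the bidual with $v(B\otimes\cK)\subset B\otimes\cK$. Its composition with the inclusion is approximately Murray--von Neumann equivalent to the identity, and hence approximately inner by \cite[Proposition 3.10]{GabeO2}.
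\end{enumerate}

\subsection*{The algebra $W$.} We take the following from \cite{Jacelon}. The algebra $W$ absorbs $\cZ$ and every matrix algebra, and $W\otimes\cO_\infty\cong W\otimes\cO_2\cong\cO_2\otimes\cK$. Every endomorphism of $W$ that preserves its tracial state $\tau$ is approximately inner \cite[Corollary 4.6]{Jacelon}.

\subsection*{Paths.} Approximate isomorphisms have a well-known local description. The point of the next lemma is that the unitaries in it can be taken to be commutators.

\begin{lemma} \label{local}
The following are equivalent for an inclusion $A\subset B$.
\begin{enumerate}[(i)]
\item The inclusion is an approximate isomorphism.
\item For all finite sets $F\subset A$ and $G\subset B$ and every $\epsilon>0$, there is $u\in U(B)$ with $\|[u,a]\|<\epsilon$ for $a\in F$ and $\dist(ubu^*,A)<\epsilon$ for $b\in G$.
\item There are $x,y\in U(B_\infty\cap A')$ such that $c:=yx^*y^*x$ satisfies $cBc^*\subset A_\infty$.
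\end{enumerate}
\end{lemma}

\begin{proof}
Lifting $c$ shows that (iii) implies (ii), and (ii) implies (i) by \cite[Proposition 2.3.5]{Rordam}. Suppose that the inclusion is approximately unitarily equivalent to an isomorphism $\gamma:A\to B$. Then $\theta:=\gamma^{-1}$, regarded as an endomorphism of $B$, is approximately inner and has range $A$.

Let $F$ and $G$ be finite sets of contractions in $B$ and let $\epsilon>0$. Choose $w_1,w_2,w_3\in U(B)$ in turn so that $\|w_ibw_i^*-\theta(b)\|<\epsilon$ for $b\in F_i$, where
\[
F_1=F,\qquad F_2=F\cup w_1^*Gw_1,\qquad F_3=F\cup\{s-1\},\quad s:=w_1^*w_2.
\]
Put $x=w_2w_1^*$ and $y=w_3w_1^*$. Both commute with $\theta(F)$ to within $2\epsilon$, and $\dist(xbx^*,A)<\epsilon$ for $b\in G$. Moreover, $yxy^*=w_3sw_3^*$ is within $\epsilon$ of $\theta(s)\in U(A)$. Hence $c=yx^*y^*x$ is within $\epsilon$ of $\theta(s)^*x$, and $\dist(cbc^*,A)<3\epsilon$ for $b\in G$. Letting $F$ and $G$ increase to dense subsets of the unit ball and $\epsilon\to0$ gives (iii).
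\end{proof}

\begin{lemma} \label{path}
Let $A\subset B$ be a nondegenerate inclusion which is an equivalence. Then there is a norm continuous path $(u_t)_{t\in[0,1]}$ in $U((B\otimes\cZ)_\infty\cap(A\otimes\cZ)')$ with
\[
u_0=1\qquad\text{and}\qquad u_1(B\otimes\cZ)u_1^*\subset(A\otimes\cZ)_\infty.
\]
In particular, the inclusion $A\otimes\cZ\subset B\otimes\cZ$ is an approximate isomorphism.
\end{lemma}

\begin{proof}
Let $C=B_\infty\cap A'$ and $N=\{x\in B_\infty:xA=Ax=0\}$. Then $N$ is an ideal of $C$, and it annihilates $B$ by nondegeneracy. The quotient $C/N$ is Kirchberg's relative central sequence algebra \cite{Kirchberg}; it has a unit, represented by an approximate unit of $A$.

Identify $B$ with the corner of $B\otimes\cK$ given by $e=1\otimes e_{11}$. If $x\in(B\otimes\cK)_\infty\cap(A\otimes\cK)'$ and $a\in A$, then $(exe)a=xa=ax=a(exe)$. It follows that $x\mapsto exe+N$ is a $^*$-homomorphism into $C/N$. By nondegeneracy, it also follows that $(exe)b=xb$ and $b(exe)=bx$ for $b\in B$.

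Let $c$ be the commutator that Lemma \ref{local} provides for $A\otimes\cK\subset B\otimes\cK$, and put $c_0=1+e(c-1)e\in 1+C$. Then
\[
c_0bc_0^*=cbc^*\in(A\otimes\cK)_\infty\cap B_\infty=A_\infty\qquad(b\in B),
\]
and the image $\bar c_0$ of $c_0$ is a commutator in $U(C/N)$. By Jiang's theorem \cite{Jiang}, the tensor product of a unital $C^*$-algebra with $\cZ$ is $K_1$-injective. So there is a path from $1$ to $\bar c_0\otimes1$ in $U((C/N)\otimes\cZ)$. Lift it to a path $(v_t)$ in $U(C\otimes\cZ)$ with $v_0=1$.

Since $\cZ$ is strongly self-absorbing, it has an asymptotically central sequence $(\lambda_n)$ of unital endomorphisms \cite[Proposition 1.10]{TW}. The $^*$-homomorphism
\[
\lambda:C\otimes\cZ\to(B\otimes\cZ)_\infty,\qquad (x_n)_n\otimes z\mapsto(x_n\otimes\lambda_n(z))_n,
\]
has range commuting with $A\otimes\cZ$, and $\lambda(N\otimes\cZ)$ annihilates $B\otimes\cZ$. Put $u_t=\lambda(v_t)$. Then $u_1(b\otimes z)u_1^*=c_0bc_0^*\otimes z\in(A\otimes\cZ)_\infty$, as required. The last statement follows from Lemma \ref{local}.
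\end{proof}

\section{A five lemma} \label{five}

For a $^*$-homomorphism $\varphi:A\to B$, let
\[
\cL_\varphi:=\{X\text{ separable}:\varphi\otimes\id_{X\otimes\cZ}\text{ is an equivalence}\}.
\]
Whether $X$ belongs to $\cL_\varphi$ depends only on the isomorphism class of $X\otimes\cZ\otimes\cK$. We say that $D$ is a \emph{retract} of $X$ if some equivalence with domain $D$ factors through $X$.

\begin{theorem} \label{closure}
The class $\cL_\varphi$ is closed under
\begin{enumerate}[(i)]
\item tensor products with arbitrary separable $C^*$-algebras;
\item retracts;
\item ideals, quotients and hereditary subalgebras;
\item sequential inductive limits;
\item extensions.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $\cL_\varphi$ contains a nonzero algebra, so that $\varphi(A)$ is full in $B$ by (E3). By (E1), (E2) and (E4), the class $\cL_\varphi$ is unchanged if we replace $B$ by the hereditary subalgebra generated by $\varphi(A)$. It is also unchanged if we then replace $\varphi$ by $\varphi\otimes\id_{\cZ\otimes\cK}$. After these reductions, $A$ and $B$ are stable, $\varphi$ is nondegenerate and conjugate to $\varphi\otimes\id_\cZ$, and $X\in\cL_\varphi$ if and only if $\varphi_X:=\varphi\otimes\id_X$ is an approximate isomorphism. In that case Lemma \ref{path} provides a path for $\varphi_X$ itself.

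(i) This is (E1).

(ii) Let $D$ be a retract of $X\in\cL_\varphi$. After stabilizing $D$ and $X$, there are maps $\alpha:D\to X$ and $\beta:X\to D$ with $\beta\circ\alpha\au\id_D$. Let $\chi$ be inverse to $\varphi_X$ modulo $\au$, and put $\psi=(\id_A\otimes\beta)\circ\chi\circ(\id_B\otimes\alpha)$. Then
\[
\varphi_D\circ\psi=(\id_B\otimes\beta)\circ\varphi_X\circ\chi\circ(\id_B\otimes\alpha)\au\id_{B\otimes D},
\]
and similarly $\psi\circ\varphi_D\au\id_{A\otimes D}$. Now apply (E2).

(iii) Let $I$ be an ideal of $X$, and suppose that $\varphi_X\au\gamma$ for an isomorphism $\gamma$. By (E3), $\gamma(A\otimes I)=B\otimes I$. The isomorphisms that $\gamma$ induces on the ideals and on the quotients are approximately unitarily equivalent, via multiplier unitaries, to $\varphi_I$ and $\varphi_{X/I}$. Finally, a hereditary subalgebra is stably isomorphic to the ideal that it generates.

(iv) Let $X=\varinjlim X_n$ with $X_n\in\cL_\varphi$. Then $\varphi_X$ is a limit of injective maps, so it is injective. Condition (ii) of Lemma \ref{local} need only be checked on finite sets coming from some stage $n$, and there it holds by assumption.

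(v) Let $0\to I\to X\to D\to0$ be exact with $I,D\in\cL_\varphi$. Since $\varphi_I$ and $\varphi_D$ are injective, so is $\varphi_X$, and we treat all three as inclusions. Write $q:B\otimes X\to B\otimes D$ for the quotient map. Fix finite sets $F\subset A\otimes X$ and $G\subset B\otimes X$ and $\epsilon>0$. We verify condition (ii) of Lemma \ref{local}, working first in the quotient and then in the ideal.

Lift the path that Lemma \ref{path} provides for $\varphi_D$ to $U(\ell_\infty(B\otimes D))$. Its coordinates are equicontinuous, so a sufficiently late coordinate is a path $u=(u_t)$ in $U(B\otimes D)$ with $u_0=1$ and
\[
\max_t\|[u_t,q(a)]\|<\epsilon\quad(a\in F),\qquad\dist(u_1q(b)u_1^*,A\otimes D)<\epsilon\quad(b\in G).
\]
Let $(e_n)$ be an approximate unit of $B\otimes I$ that is quasicentral in $B\otimes X$. The formula $\pi(f\otimes q(x))=(f(1-e_n)x)_n$ defines a $^*$-homomorphism
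\[
\pi:C_0((0,1],B\otimes D)\to(B\otimes X)_\infty.
\]
For $g$ in its domain and $x\in B\otimes X$, we have $[\pi(g),x]=\pi([g,q(x)])$, and $q$ maps $\pi(g)$ to $g(1)$. Lift the unitary $1+\pi(u-1)$ to a sequence in $U(B\otimes X)$ and let $U$ be a sufficiently late term. Then $\|[U,a]\|<\epsilon$ for $a\in F$, and $\dist(q(UbU^*),A\otimes D)<\epsilon$ for $b\in G$. Hence there are $a_b\in A\otimes X$ and $x_b\in B\otimes I$ with
\begin{equation} \label{step1}
\|UbU^*-a_b-x_b\|<\epsilon\qquad(b\in G).
\end{equation}

Next, let $Y=(B\otimes I)_\infty\cap(A\otimes I)'$, and let $v=(v_t)$ be the path in $U(Y)$ that Lemma \ref{path} provides for $\varphi_I$. Let $(h_k)$ be an approximate unit of $A\otimes I$ that is quasicentral in $A\otimes X$. By nondegeneracy it is also an approximate unit of $B\otimes I$. Each $h_k$ commutes with $Y$, so there are $^*$-homomorphisms
\[
\pi_k:C_0((0,1],Y)\to(B\otimes I)_\infty,\qquad\pi_k(f\otimes y)=f(h_k)y.
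\]
For $a\in A\otimes X$, the element $af(h_k)$ lies in $A\otimes I$, so $[f(h_k)y,a]=y[f(h_k),a]$. Checking on elementary tensors, we therefore find that, as $k\to\infty$,
\[
[\pi_k(g),a]\to0,\qquad\pi_k(g)x\to g(1)x,\qquad x\pi_k(g)\to xg(1)
\]
for all $g\in C_0((0,1],Y)$, $a\in A\otimes X$ and $x\in B\otimes I$. Thus the unitaries $V_k=1+\pi_k(v-1)$ asymptotically commute with $A\otimes X$, and $V_kx_bV_k^*\to v_1x_bv_1^*\in(A\otimes I)_\infty$. Fix a large $k$ and take a late term of a lift of $V_k$. This gives $V\in U(B\otimes I)$ with
\[
\|[V,a]\|<\epsilon\quad(a\in F\cup\{a_b:b\in G\}),\qquad\dist(Vx_bV^*,A\otimes I)<\epsilon\quad(b\in G).
\]
Then $VU$ commutes with $F$ to within $2\epsilon$, and by (\ref{step1}) it conjugates $G$ to within $3\epsilon$ of $A\otimes X$. So $X\in\cL_\varphi$ by Lemma \ref{local}.
\end{proof}

\section{The construction of $\cZ$ from $W$ and $\cO_\infty$} \label{construction}

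We need the following special case of the classification of unital embeddings \cite[Theorem B]{CGSTW}. (It is shown in \cite[\S3]{CGSTW} that a morphism of $K$-theory and traces extends to the total invariant used there.)

\begin{theorem}[Carri\'on--Gabe--Schafhauser--Tikuisis--White] \label{embed}
Let $A$ be a unital, separable, nuclear $C^*$-algebra that satisfies the UCT, and let $\rho$ be a faithful tracial state on $A$ with $\rho_*(K_0(A))=\mathbb{Z}$. Then there is a unital embedding $\kappa:A\to\cZ$ with $\tau_\cZ\circ\kappa=\rho$.
\end{theorem}

Extensions by $W$ have been studied by Lin and Ng \cite{LN}. The one that we use has a faithful trace even though its quotient is purely infinite.

\begin{proposition} \label{extension}
There are a unital extension
\[
0\to W\to\cT\to\cO_\infty\to0
\]
and a unital embedding $\kappa:\cT\to\cZ$ whose restriction $\iota:W\to\cZ$ preserves the trace.
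\end{proposition}

\begin{proof}
Let $(e_n)$ be an approximate unit of $W$ with $e_{n+1}e_n=e_n$. For $m>n$ we have $d_\tau(e_m-e_n)\le1-\tau(e_{n-1})$, which tends to $0$. Since $W$ is $\cZ$-stable, it has strict comparison \cite{RordamZ}, so $W$ has continuous scale. By \cite{Lin}, the corona algebra $M(W)/W$ is therefore simple and purely infinite. In particular, it contains a unital copy of $\cO_\infty$. Let $\cT\subset M(W)$ be the preimage of this copy.

Being an extension of $\cO_\infty$ by $W$, the algebra $\cT$ is separable and nuclear and satisfies the UCT. Since $K_*(W)=0$, we have $K_0(\cT)=\mathbb{Z}[1]$ and $K_1(\cT)=0$. The trace of $W$ extends to a faithful tracial state on $M(W)$, and we apply Theorem \ref{embed} to its restriction to $\cT$.
\end{proof}

The composition
\begin{equation} \label{retract}
\cZ\xrightarrow{\ 1\otimes\id\ }\cT\otimes\cZ\xrightarrow{\ \kappa\otimes\id\ }\cZ\otimes\cZ
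\end{equation}
is the second factor embedding, which is an approximate isomorphism. So $\cZ$ is a retract of $\cT\otimes\cZ$. An approximate intertwining then shows that $\cZ$ is a stationary inductive limit of copies of $\cT\otimes\cZ$, which is again an extension of $\cO_\infty$ by $W$. We will only need the retraction.

\begin{proof}[Proof of Theorem \ref{localglobal}]
All of the algebras in (ii) and (iii) are $\cZ$-stable. So these conditions say that the algebras in question belong to $\cL_\varphi$, and both follow from (i) by (E1).

Suppose that (ii) holds. Then $\cT\in\cL_\varphi$ by Theorem \ref{closure}(v). Hence $\cT\otimes\cZ\in\cL_\varphi$, and $\cZ\in\cL_\varphi$ by (\ref{retract}). Since $\cZ\otimes\cZ\cong\cZ$, this is (i). If $\varphi$ is also nondegenerate, then Lemma \ref{path}, applied to $\varphi\otimes\id_\cZ$, gives the last statement of the theorem.

It remains to show that (iii) implies $\cO_\infty\in\cL_\varphi$. For a countable $\mathbb{Z}/2$-graded abelian group $G$, let $P_G$ be the stable UCT Kirchberg algebra with $K_*(P_G)=G$, and call $G$ \emph{good} if $P_G\in\cL_\varphi$. By assumption, $\mathbb{Q}$ and each $\mathbb{Z}/p$ are good in degree $0$. Tensoring with $P_{(0,\mathbb{Z})}$ shows that shifts of good groups are good. Increasing unions of good groups are good, by the Kirchberg--Phillips theorem and Theorem \ref{closure}(iv).

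We claim that if $G$ and $H$ are good and $X$ is an extension of $P_H$ by $P_G$, then $K_*(X)$ is good. The algebra $X$ lies in $\cL_\varphi$, is nuclear and $\cO_\infty$-stable, and satisfies the UCT. It has finitely many ideals, so it contains a full properly infinite projection \cite[Proposition 2.7]{PR}. By Kirchberg's existence theorem \cite[Theorem A]{GabeOinf}, every $KK$-class between separable nuclear algebras is induced by a $^*$-homomorphism when the target contains such a projection. So for $P=P_{K_*(X)}$ there are maps $P\to X\to P$ that induce mutually inverse $KK$-equivalences. We may take them to be full, and then their composition is an equivalence by the Kirchberg--Phillips theorem. The claim follows from Theorem \ref{closure}(ii).

By the UCT, every group extension of $H$ by $G$, and every degree one boundary map $H\to G$, arises from such an $X$. Hence every $\mathbb{Z}/n$ is good, and so is $\mathbb{Q}/\mathbb{Z}$. Finally, take $H=(\mathbb{Q},0)$ and $G=(0,\mathbb{Q}/\mathbb{Z})$, with the quotient map as the boundary map. Then $K_*(X)=(\mathbb{Z},0)$, so $\cO_\infty\in\cL_\varphi$.
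\end{proof}

\begin{remark}
Neither half of condition (ii) can be omitted. The unit map $\mathbb{C}\to\cO_\infty$ becomes an equivalence on tensoring with $\cO_\infty$, but not with $W$. The map $\iota:W\to\cZ$ becomes an equivalence on tensoring with $W$ (Proposition \ref{basic} below), but not with $\cO_\infty$.
\end{remark}

\begin{corollary} \label{finite}
Let $E$ be a unital, stably finite, strongly self-absorbing $C^*$-algebra. A separable $\cZ$-stable $C^*$-algebra $A$ is $E$-stable if and only if $A\otimes\cO_\infty$ is $E$-stable.
\end{corollary}

\begin{proof}
One direction is trivial. For the other, $A\otimes W$ is $E$-stable by Theorem \ref{mono}. So by Theorem \ref{tw}, the map $\varphi=\id_A\otimes1_E$ satisfies condition (ii) of Theorem \ref{localglobal}. It is nondegenerate, and hence $A\otimes\cZ\cong A\otimes E\otimes\cZ$.
\end{proof}

\section{Nonunital strongly self-absorbing $C^*$-algebras} \label{nonunital}

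\begin{definition} \label{ssa}
A nonzero separable $C^*$-algebra $D$ is \emph{strongly self-absorbing} if there are a unital $C^*$-algebra $E$, strongly self-absorbing in the sense of \cite{TW}, and a $^*$-homomorphism $\iota:D\to E$ such that $D\cong D\otimes E$ and
\[
\id_D\otimes\iota:D\otimes D\to D\otimes E
\]
is an approximate isomorphism.
\end{definition}

\begin{proposition} \label{basic}
\begin{enumerate}[(i)]
\item For unital $D$, Definition \ref{ssa} agrees with the definition of Toms and Winter.
\item $W$ is strongly self-absorbing, with $E=\cZ$ and $\iota$ as in Proposition \ref{extension}.
\item Every strongly self-absorbing $D$ is simple and nuclear. Either $D$ and $E$ are purely infinite, or $D$ is monotracial with tracial state $\tau_E\circ\iota$. In the second case, $D\otimes W\cong W$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $D$ is as in \cite{TW}, take $E=D$ and $\iota=\id_D$. Conversely, let $D$ be unital and satisfy Definition \ref{ssa}. Then $D\ne\mathbb{C}$, and $\iota$ is unital because $\id_D\otimes\iota$ is. So $(\id_D\otimes\iota)\circ(\id_D\otimes1_D)=\id_D\otimes1_E$, which is an approximate isomorphism by Theorem \ref{tw}. By (E2), so is $\id_D\otimes1_D$.

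(ii) The map $\id_W\otimes\iota$ preserves the trace, and both its domain (Theorem \ref{mono}) and its codomain are isomorphic to $W$. Trace-preserving endomorphisms of $W$ are approximately inner.

(iii) Let $\gamma\au\id_D\otimes\iota$ be an isomorphism. For separable $X$, let $J$ be the kernel of $\id_X\otimes\iota:X\otimes D\to X\otimes E$. Tensoring this map with $\id_D$ gives an equivalence, so $J\otimes D=0$ and hence $J=0$. Since $E$ is nuclear, $\id_X\otimes\iota$ factors through $X\otimes_{\min}D$. Thus $D$ is nuclear, and $\iota$ is injective. If $I$ is a nonzero ideal of $D$, then $\gamma(D\otimes I)=D\otimes E$ by (E3) and simplicity of $E$. So $I=D$, and $D$ is simple.

If $E$ is purely infinite, then so is $D\cong D\otimes E$. Otherwise, put $\sigma=\tau_E\circ\iota$. Every densely defined lower semicontinuous trace on $D\otimes E$ has the form $\rho\otimes\tau_E$, and $\gamma$ pulls it back to $\rho\otimes\sigma$. So every such trace on $D\otimes D$ has the form $\rho\otimes\sigma$. Applying this to $\sigma\otimes\sigma'$ shows that every trace $\sigma'$ on $D$ is a multiple of $\sigma$. Taking $\rho=\sigma$ and comparing norms gives $\|\sigma\|^2=\|\sigma\|$, so $\sigma$ is a state. The last claim is Theorem \ref{mono}.
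\end{proof}

Thus $W$ sits at the top of the stably finite hierarchy, as Jacelon anticipated. To describe $D$-stability without stabilizing, we must deal with the fact that $\iota$ is degenerate when $D$ is nonunital.

\begin{lemma} \label{rotation}
Let $E$ be unital and strongly self-absorbing, and let $z\in E$ be a nonzero positive contraction. If $E$ has a trace $\tau_E$, assume that $d_{\tau_E}(z)=1$. Put $E_z=\overline{zEz}$. If $A$ has no nonzero unital quotient, then the inclusion $A\otimes E_z\subset A\otimes E$ is an approximate isomorphism.
\end{lemma}

\begin{proof}
Let $h\in A$ be a strictly positive contraction. For $\delta>0$, let $f_\delta$ be $0$ on $[0,\delta]$, $1$ on $[2\delta,\infty)$ and linear in between, and put $g_\delta=1-f_\delta$. We verify condition (ii) of Lemma \ref{local}. We may assume that $F$ and $G$ consist of positive elements and that, for some $\delta>0$ and $e:=f_\delta(h)$,
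\[
(e\otimes1)x=x\quad(x\in F\cup G),\qquad(1\otimes f_\delta(z))x=x\quad(x\in F).
\]

Let $b=k(h)$, where $k$ is continuous, positive on $(0,\delta)$ and zero elsewhere. Then $be=0$. In the quotient of $A$ by the ideal generated by $b$, the spectrum of $h$ misses $(0,\delta)$. That quotient is therefore unital, and hence zero. So $b$ is full, and $f_{\delta/2}(h)\precsim b\otimes1_N$ in the sense of Cuntz for some $N$.

There is $0<\eta\le\delta/2$ with $g_{2\eta}(z)\otimes1_N\precsim z$. This is automatic if $E$ is purely infinite. Otherwise it follows from strict comparison, since $d_{\tau_E}(g_{2\eta}(z))\to1-d_{\tau_E}(z)=0$ as $\eta\to0$. Hence $f_{\delta/2}(h)\otimes g_{2\eta}(z)\precsim b\otimes z$. The left-hand side acts as a unit on $e\otimes g_\eta(z)$, so there is $y\in A\otimes E$ with
\[
|y|=e\otimes g_\eta(z)\qquad\text{and}\qquad yy^*\in\overline{(b\otimes z)(A\otimes E)(b\otimes z)}.
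\]
Note that $y^2=0$. Put $u=\exp(\frac\pi2(y-y^*))\in U(A\otimes E)$. If $(e\otimes1)x=x$, then $y^*x=0$ and $|y|x=(1\otimes g_\eta(z))x$. Expanding the exponential gives
\[
ux=\big(1\otimes\cos(\tfrac\pi2g_\eta(z))\big)x+y\,s(|y|)x,\qquad s(t):=\sin(\tfrac\pi2t)/t.
\]
For $x\in F$ we have $|y|x=0$, so $ux=x$ and $u$ commutes with $x$. In general, $\cos(\frac\pi2g_\eta)$ vanishes at $0$, so $ux$ lies in the closed right ideal generated by the hereditary subalgebra $A\otimes E_z$. Applying this to $x^{1/2}$ for $x\in G$ gives $uxu^*\in A\otimes E_z$.
\end{proof}

\begin{theorem} \label{criterion}
Let $D$ be nonunital and strongly self-absorbing, with $\iota:D\to E$ as in Definition \ref{ssa}. A separable $C^*$-algebra $A$ is $D$-stable if and only if
\begin{enumerate}[(a)]
\item $A$ is $E$-stable,
\item $A\in\cL_\iota$, and
\item $A$ has no nonzero unital quotient.
\end{enumerate}
In this case, $\id_A\otimes\iota:A\otimes D\to A\otimes E$ is an approximate isomorphism.
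\end{theorem}

\begin{proof}
The algebra $D$ is $E$-stable and lies in $\cL_\iota$, so the same is true of $A\otimes D$. Since $D$ is simple and nuclear, every ideal of $A\otimes D$ has the form $I\otimes D$. So every nonzero quotient has the form $(A/I)\otimes D$, and is nonunital. This shows that the conditions are necessary.

Conversely, suppose that they hold. Then $A\cong A\otimes\cZ$ by (a). Let $z$ be the image under $\iota$ of a strictly positive contraction of $D$, and factor $\id_A\otimes\iota$ as
\[
A\otimes D\longrightarrow A\otimes E_z\longrightarrow A\otimes E.
\]
The second map is an approximate isomorphism by Lemma \ref{rotation}, which applies by (c) and Proposition \ref{basic}(iii). The composition is an equivalence by (b), and therefore so is the first map. That map is nondegenerate and conjugate to its tensor product with $\id_\cZ$, so it is an approximate isomorphism by Lemma \ref{path}. Hence $A\otimes D\cong A\otimes E\cong A$.
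\end{proof}

Taking $D=W$ in the next corollary proves Theorem \ref{permanence}.

\begin{corollary} \label{general}
Let $D$ be nonunital and strongly self-absorbing. Among separable $C^*$-algebras, $D$-stability passes to ideals, quotients, extensions and inductive limits. If $A$ is $D$-stable, then a hereditary subalgebra of $A\otimes\cK$ is $D$-stable if and only if it has no nonzero unital quotient.
\end{corollary}

\begin{proof}
Ideals and quotients of $A\otimes D$ have the form $I\otimes D$ and $(A/I)\otimes D$, and $D\cong D\otimes D$. Conditions (a) and (b) of Theorem \ref{criterion} are preserved by all of the remaining operations, by Theorems \ref{tw} and \ref{closure}. It remains to check that (c) passes to extensions and inductive limits. An algebra with a nonzero unital quotient has a simple one, and a simple quotient of an extension is a quotient of one of its two ends. If $\varinjlim A_n$ has a nonzero unital quotient, then the image of some $A_n$ contains an invertible element of that quotient, and so is unital.
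\end{proof}

\begin{remark}
If $A$ is $W$-stable and all of its quotients are stably finite, then every hereditary subalgebra of $A$ is $W$-stable. Indeed, a nonzero unital quotient of a hereditary subalgebra would be stably finite and, its stabilization being $W$-stable, would have $K_0=0$.
\end{remark}

\begin{remark}
No theory with these permanence properties can include the algebra $\cZ_0$ of \cite{GL}, because \emph{$\cZ_0$-stability does not pass to extensions}. Recall that $\cZ_0$ is simple, nuclear, monotracial and $KK$-equivalent to $\mathbb{C}$, and that its trace vanishes on $K_0$. Both $W\otimes\cK$ and $\cO_\infty\otimes\cK$ are $\cZ_0$-stable, by Theorem \ref{mono} and the Kirchberg--Phillips theorem. The extension $\cT\otimes\cK$ has a trace that is nonzero on $K_0$. By the K\"unneth theorem, $\cT\otimes\cK\otimes\cZ_0$ has no such trace.
\end{remark}

\section{$W$-stability} \label{stability}

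We first verify (\ref{razak}) for $W$ itself. (For simple nuclear $KK$-contractible algebras, relations of this kind also come from the stable uniqueness theorem of \cite{EGLN}.)

\begin{lemma} \label{model}
For every finite set $F\subset W$ and $\epsilon>0$, there are $n\in\mathbb{N}$ and $u\in U(M_{n+1}(W))$ satisfying (\ref{razak}).
\end{lemma}

\begin{proof}
Under an isomorphism $M_{n+1}(W)\cong W$, the two maps in (\ref{razak}) become endomorphisms $\theta_0$ and $\theta_1$ of $W$ with $\tau\circ\theta_0=\frac{n}{n+1}\tau$ and $\tau\circ\theta_1=\tau$. We may assume that $F$ lies in a building block $B\subset W$.

Razak's local uniqueness theorem (\cite[Theorem 4.1]{Razak}, restated as \cite[Proposition 4.3]{Jacelon}) provides finitely many nonzero positive test elements $\zeta_j,\sigma_j\in B$, depending only on $F$ and $\epsilon$, with the following property. Two maps from $B$ to a building block are unitarily equivalent to within $\epsilon/3$ on $F$, provided that they satisfy an eigenvalue condition and that, for some $m>0$ and every tracial state, their values at each $\zeta_j$ exceed $m$ and their values at each $\sigma_j$ differ by less than $m$.

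Put $m=\frac12\min_j\tau(\zeta_j)$. For large $n$, the restrictions of $\theta_0$ and $\theta_1$ to $B$ satisfy these strict inequalities for the trace $\tau$. We conclude as in the proof of \cite[Lemma 4.1(ii)]{Jacelon}. By semiprojectivity of $B$, both restrictions can be perturbed, by an arbitrarily small amount on $F$ and on the test elements, to maps into a building block of $W$. In a sufficiently late building block, the inequalities hold for every tracial state because $\tau$ is unique, and the eigenvalue condition holds because $W$ is simple. So the local uniqueness theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{absorption}]
(i) $\Rightarrow$ (iii). The algebra $A\otimes W$ is $\cZ$-stable. Approximate a given finite subset by sums of elementary tensors, and use $1\otimes u$ with $u$ as in Lemma \ref{model}.

(iii) $\Rightarrow$ (ii). Suppose that $a\in A$ lifts the unit of a nonzero quotient. In that quotient, (\ref{razak}) with $\epsilon=1$ would make $\diag(1,\ldots,1,0)$ invertible. So $A$ has no nonzero unital quotient.

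For a nonzero projection $p\in\cO_\infty\otimes\cK$, define $j_p:A\to A\otimes\cO_\infty\otimes\cK$ by $j_p(a)=a\otimes p$. Up to conjugation by a multiplier unitary, $j_p$ depends only on $[p]\in K_0(\cO_\infty)=\mathbb{Z}$. Fix a nonzero projection $p_0$ of class $0$, and put $p_k=1\otimes(e_{11}+\cdots+e_{kk})$ for $k\geq1$.

Given $F$ and $\epsilon$, take $n$ and $u$ as in (\ref{razak}), and choose a nonzero projection $r$ of class $-n$ orthogonal to $p_{n+1}$. Extend $u\otimes1_{\cO_\infty}$ by the identity on the complement of $p_{n+1}$. The resulting unitary conjugates $j_{p_n+r}$ to within $\epsilon$ of $j_{p_{n+1}+r}$ on $F$. These two projections have classes $0$ and $1$, whatever $n$ is, so
\[
j_{p_0}\au j_{p_1}.
\]
Now $j_{p_1}\otimes\id_{\cO_\infty}$ is an equivalence, because $\cO_\infty$ is strongly self-absorbing. On the other hand, $j_{p_0}$ factors through $A\otimes\cO_2$, because $\cO_2$ embeds unitally in the corner defined by $p_0$. So $A\otimes\cO_\infty$ is a retract of $A\otimes\cO_2\otimes\cO_\infty$. The latter belongs to $\cL_\eta$, where $\eta:\mathbb{C}\to\cO_2$ is the unit map, and by Theorem \ref{closure}(ii) so does $A\otimes\cO_\infty$. Thus $A\otimes\cO_\infty\otimes\cK$ is $\cO_2$-stable, and so is its corner $A\otimes\cO_\infty$.

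(ii) $\Rightarrow$ (i). Let $\iota:W\to\cZ$ be as in Proposition \ref{extension}, and put $\varphi=\id_A\otimes\iota$. Then $\varphi\otimes\id_W$ is an equivalence by Proposition \ref{basic}(ii). The map $\iota\otimes\id_{\cO_2}$ is a nonzero map from $\cO_2\otimes\cK$ to $\cO_2$, so it is an equivalence by the Kirchberg--Phillips theorem. Since $A\otimes\cO_\infty$ has $\cO_2$ as a tensor factor, $\varphi\otimes\id_{\cO_\infty}$ is an equivalence as well. By Theorem \ref{localglobal}, $\varphi\otimes\id_\cZ$ is an equivalence, i.e.\ $A\in\cL_\iota$. Theorem \ref{criterion} now gives $A\cong A\otimes W$.
\end{proof}

\begin{remark}
Write $F(A)$ for Kirchberg's central sequence algebra. A separable algebra $A$ absorbs a unital strongly self-absorbing algebra $E$ if and only if $E$ maps unitally to $F(A)$ \cite{Kirchberg,TW}. So an algebra $A$ without nonzero unital quotients is $W$-stable if and only if there are unital maps
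\[
\cZ\to F(A)\qquad\text{and}\qquad\cO_2\to F(A\otimes\cO_\infty).
\]
This gives a relationship between central sequences and $W$-stability of the kind sought in \cite[\S6]{Jacelon}. An asymptotically central copy of $W$ is not enough: $\cQ\otimes\cK$ has one \cite[Theorem 6.4]{Jacelon}, but has nonzero $K$-theory.
\end{remark}

Theorem \ref{absorption} converts results about $\cO_2$-stability into results about $W$-stability. We end with two examples.

\begin{corollary}
Let $X$ be a locally compact metrizable space of finite covering dimension. A separable $C_0(X)$-algebra is $W$-stable if and only if all of its fibres are.
\end{corollary}

\begin{proof}
Fibres are quotients, so the condition is necessary. Conversely, the corresponding statements for $\cZ$ and $\cO_2$ are proved in \cite{HRW}. We apply them to $A$ and to $A\otimes\cO_\infty$, whose fibres are $A_x\otimes\cO_\infty$. A simple unital quotient of $A$ would factor through a fibre, so there is none. Thus $A$ satisfies condition (ii) of Theorem \ref{absorption}.
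\end{proof}

\begin{corollary} \label{nuclear}
A separable nuclear $C^*$-algebra $A$ is $W$-stable if and only if it is $\cZ$-stable, it has no nonzero unital quotient, and each of its ideals is $KK$-equivalent to $0$.
\end{corollary}

\begin{proof}
By a theorem of Gabe \cite{GabeLift}, a separable, nuclear, $\cO_\infty$-stable algebra is $\cO_2$-stable if and only if each of its ideals is $KK$-equivalent to $0$. The ideals of $A\otimes\cO_\infty$ are the algebras $I\otimes\cO_\infty$, and $I\otimes\cO_\infty$ is $KK$-equivalent to $I$.
\end{proof}

Corollary \ref{nuclear} describes intrinsically the class covered by \cite{OpenAI}. It consists of the stable, separable, nuclear, $\cZ$-stable algebras all of whose ideals are $KK$-contractible.

\begin{thebibliography}{99}

\bibitem{Brown} L. G. Brown, \emph{Stable isomorphism of hereditary subalgebras of $C^*$-algebras}, Pacific J. Math. \textbf{71} (1977).

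\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $^*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, Acta Math., to appear; arXiv:2307.06480.

\bibitem{CE} J. Castillejos and S. Evington, \emph{Nuclear dimension of simple stably projectionless $C^*$-algebras}, Anal. PDE \textbf{13} (2020).

\bibitem{CH} J. Cuntz and N. Higson, \emph{Kuiper's theorem for Hilbert modules}, Contemp. Math. \textbf{62} (1987).

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{The classification of simple separable $KK$-contractible $C^*$-algebras with finite nuclear dimension}, J. Geom. Phys. \textbf{158} (2020).

\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, \emph{Classification of reduced free products of nuclear $C^*$-algebras}, arXiv:2610.36459.

\bibitem{GabeO2} J. Gabe, \emph{A new proof of Kirchberg's $\cO_2$-stable classification}, J. Reine Angew. Math. \textbf{761} (2020).

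\bibitem{GabeLift} J. Gabe, \emph{Lifting theorems for completely positive maps}, J. Noncommut. Geom. \textbf{16} (2022).

\bibitem{GabeOinf} J. Gabe, \emph{Classification of $\cO_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{293} (2024).

\bibitem{GL} G. Gong and H. Lin, \emph{On classification of non-unital amenable simple $C^*$-algebras, II}, J. Geom. Phys. \textbf{158} (2020).

\bibitem{HRW} I. Hirshberg, M. R\o rdam and W. Winter, \emph{$C_0(X)$-algebras, stability and strongly self-absorbing $C^*$-algebras}, Math. Ann. \textbf{339} (2007).

\bibitem{Jacelon} B. Jacelon, \emph{A simple, monotracial, stably projectionless $C^*$-algebra}, J. Lond. Math. Soc. (2) \textbf{87} (2013). Numbering follows the arXiv version.

\bibitem{Jiang} X. Jiang, \emph{Nonstable $K$-theory for $\cZ$-stable $C^*$-algebras}, arXiv:math/9707228.

\bibitem{Kirchberg} E. Kirchberg, \emph{Central sequences in $C^*$-algebras and strongly purely infinite algebras}, Abel Symp. \textbf{1}, Springer, 2006.

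\bibitem{Lin} H. Lin, \emph{Simple $C^*$-algebras with continuous scales and simple corona algebras}, Proc. Amer. Math. Soc. \textbf{132} (2004).

\bibitem{LN} H. Lin and P. W. Ng, \emph{Extensions of $C^*$-algebras by a small ideal}, arXiv:2006.00132.

\bibitem{Nawata} N. Nawata, \emph{A characterization of the Razak--Jacelon algebra}, Anal. PDE \textbf{16} (2023).

\bibitem{NawataFree} N. Nawata, \emph{Tensor products of the Razak--Jacelon algebra and reduced free group $C^*$-algebras}, arXiv:2612.03081.

\bibitem{OpenAI} OpenAI, \emph{The trace cone classifies Razak--Jacelon stabilizations}, preprint, September 2026, github.com/openai/math.

\bibitem{PR} C. Pasnicu and M. R\o rdam, \emph{Purely infinite $C^*$-algebras of real rank zero}, J. Reine Angew. Math. \textbf{613} (2007).

\bibitem{Razak} S. Razak, \emph{On the classification of simple stably projectionless $C^*$-algebras}, Canad. J. Math. \textbf{54} (2002).

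\bibitem{Rordam} M. R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002.

\bibitem{RordamZ} M. R\o rdam, \emph{The stable and the real rank of $\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem{RW} M. R\o rdam and W. Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010).

\bibitem{Schafhauser} C. Schafhauser, \emph{$KK$-rigidity of simple nuclear $C^*$-algebras}, arXiv:2408.02745.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{WinterZ} W. Winter, \emph{Strongly self-absorbing $C^*$-algebras are $\cZ$-stable}, J. Noncommut. Geom. \textbf{5} (2011).

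\bibitem{WinterLoc} W. Winter, \emph{Localizing the Elliott conjecture at strongly self-absorbing $C^*$-algebras}, J. Reine Angew. Math. \textbf{692} (2014).

\end{thebibliography}

\end{document}
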